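\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\title{Optimal Online Edge Coloring via Independent Signals and Stationary Queues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, how many colors beyond the maximum degree $\Delta$ a randomized algorithm needs to edge color an $n$-vertex graph under online \emph{edge arrivals} against an oblivious adversary. For $n\ge\Delta^2$ the answer is
$\Theta\big(\min\{\Delta,\ \sqrt{\Delta\log\Delta}+(\Delta\log n)^{1/3}\}\big)$,
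and the upper bound holds for all $n$. In particular, the $\Delta+O(\sqrt\Delta\log n)$ colors conjectured by Bar-Noy, Motwani, and Naor suffice. Our algorithm reduces to a matching problem on bipartite graphs, in which each vertex can treat its neighbors as exactly independent.
\end{abstract}

\maketitle

\section{Introduction}

An edge coloring of a graph gives different colors to edges that share a vertex. A simple graph of maximum degree $\Delta$ needs $\Delta$ colors, and Vizing \cite{Viz64} proved that $\Delta+1$ are enough. In the online problem, introduced by Bar-Noy, Motwani, and Naor \cite{BMN92}, the algorithm is told only the $n$ vertices and the degree bound $\Delta$. The edges then arrive one at a time, and each must be colored permanently on arrival. Throughout this paper the adversary is \emph{oblivious}: the graph and the arrival order are fixed before the algorithm makes its random choices.

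The greedy algorithm uses at most $2\Delta-1$ colors. Bar-Noy, Motwani, and Naor showed that this cannot be improved when $\Delta$ is very small in terms of $n$. They conjectured that randomization gives $(1+o(1))\Delta$ colors for $\Delta=\omega(\log n)$ and, in the quantitative form recorded in \cite{KLSST22}, that $\Delta+O(\sqrt\Delta\log n)$ colors suffice. Kulkarni, Liu, Sah, Sawhney, and Tarnawski \cite{KLSST22} were the first to beat greedy under general edge arrivals, with $(\frac e{e-1}+o(1))\Delta$ colors. Blikstad, Svensson, Vintan, and Wajc \cite{BSVW24} then settled the first-order term, using
\[
\Delta+O\big(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n\big)
\]
colors, and they later obtained $(1+o(1))\Delta$ colors for all $\Delta=\omega(\sqrt{\log n})$ \cite{BSVW25}. The best lower bound valid for all $\Delta$ has been $\Delta+\Omega(\sqrt\Delta)$ \cite{CW18,CPW19}. We close the gap by improving both sides. Define
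\[
q^*(n,\Delta):=\min\Big\{\Delta,\ \sqrt{\Delta\log\Delta}+(\Delta\log n)^{1/3}\Big\}.
\]

\begin{theorem}\label{thm:main}
There is a randomized online algorithm that edge colors every $n$-vertex graph of maximum degree at most $\Delta$ using $\Delta+O(q^*(n,\Delta))$ colors with probability at least $1-1/n$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all sufficiently large $\Delta$ and all $n\ge\Delta^2$. For every randomized online algorithm there is an $n$-vertex bipartite input of maximum degree at most $\Delta$ on which it uses more than $\Delta+c\,q^*(n,\Delta)$ colors with probability at least $1/2$.
\end{theorem}

Since $q^*=O(\sqrt{\Delta\log n})$, Theorem~\ref{thm:main} gives the conjectured number of colors with room to spare. For $\Delta\ge\log^2n$ the excess over $\Delta$ is $O(\sqrt{\Delta\log\Delta})$, which does not depend on $n$. Also $q^*=o(\Delta)$ exactly when $\Delta=\omega(\sqrt{\log n})$, so we recover the randomized threshold of \cite{BSVW25}.

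We also determine the optimal guarantee for the underlying matching problem. The previous upper bound on the error term in the denominator was $O(\Delta^{3/4}\log^{1/2}\Delta)$ \cite{BSVW24}.

\begin{theorem}\label{thm:matching}
For all sufficiently large $\Delta$ there is an online matching algorithm that, on every graph of maximum degree at most $\Delta$, matches each edge with probability at least $1/(\Delta+O(\sqrt{\Delta\log\Delta}))$. Conversely, if an online algorithm matches each edge with probability at least $1/(\Delta+q)$ on all bipartite graphs with $6\Delta$ vertices and maximum degree at most $\Delta$, then $q=\Omega(\sqrt{\Delta\log\Delta})$.
\end{theorem}

We make two remarks on scope. Our results concern the number of colors, and we make no claim about running time. Also, \cite{BMN92} proposed a specific algorithm, which picks a uniformly random available color. Ours is different, and we do not analyze theirs.

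\subsection*{Outline}
Section~\ref{sec:techniques} is an informal overview, and Section~\ref{sec:history} discusses earlier work. Sections~\ref{sec:reduction} and~\ref{sec:algorithm} prove the upper bounds, and Section~\ref{sec:tight} proves the lower bounds. Section~\ref{sec:conclusions} lists open problems. All graphs are simple, all logarithms are natural, and all implied constants are absolute.

\section{Techniques and Overview of the Proof}\label{sec:techniques}

This section is informal, and the proofs do not depend on it. Suppose first that we want to match every edge with probability $1/C$, where $C=\Delta+q$. On a tree, the two endpoints of an arriving edge are independent, and $q=O(\sqrt\Delta)$ suffices \cite{KLSST22}. The difficulty in general is correlation.

\subsection*{Weights}
We begin with an idea from \cite{BSVW24}. Each vertex $v$ keeps a number $F_v$, which records its chance of having stayed unmatched along the current execution. The weight $w_v=\one[v\text{ unmatched}]/F_v$ is then a martingale, and an edge $(u,v)$ is matched with probability about $w_uw_v/C$. This works as long as no $F_v$ gets too small.

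\subsection*{Independent signals}
Our first step is to hide the weights. When $(u,v)$ arrives, $u$ sends $v$ a single bit, which is $1$ with probability proportional to $w_u$, and $v$ does the same. The edge can be matched only if both bits are $1$. In a bipartite graph no edge joins two neighbors of $v$, so every product of their weights is a martingale. It follows that the bits received by $v$ are \emph{exactly independent}, even after reweighting by $w_v$. Thus each vertex sees its neighborhood as if the graph were a tree.

\subsection*{A stationary queue}
Each vertex now faces a one-dimensional problem. Independent requests arrive, each would lower $F_v$ by a known amount $j$, and $v$ must never fall more than about $\sigma\approx q/C$ below its expected trajectory. We show that it is enough to decline a $j/\sigma$ fraction of each request on average. The rule comes from a queue whose law is the same at every step.

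If $v$ has room for about $a$ more edges, its neighbor sees requests of size $j\approx1/a$, and declines a fraction $1/(a\sigma)$ of them. Making up for this costs $v$ a total of $\sum_a 1/(a\sigma C)\approx(\log\Delta)/q$. This is at most $q/C$ once $q^2\gtrsim\Delta\log\Delta$.

\subsection*{From matchings to colorings}
As in \cite{CPW19,SW21}, we remove one matching per color. A given vertex falls $q$ matchings behind with probability $e^{-\Omega(q)}$, which is too large for a union bound when $q\ll\log n$. We therefore allow such \emph{bad} vertices, and let them use colors that their neighbors hold in reserve. This succeeds if every vertex has fewer than $k\approx q^2/\Delta$ bad neighbors. By splitting the vertices into random groups in each round, we show that $k$ given vertices are all bad with probability $e^{-\Omega(qk)}=e^{-\Omega(q^3/\Delta)}$. This is the source of the term $(\Delta\log n)^{1/3}$.

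\subsection*{Lower bounds}
Edges between two equal-sized sets $L$ and $R$ cannot change the difference between their fractions of unmatched vertices. Passing to random subsets of $L$ and $R$ adds variance about $1/\Delta$ to this difference. We arrange to do so $\Omega(\log\Delta)$ times, which forces $q/\Delta\gtrsim\sqrt{(\log\Delta)/\Delta}$. For the other term, we build $e^{O(q^2/\Delta)}$ stars and show that some $O(q)$ further edges defeat the algorithm. An oblivious adversary guesses these edges with probability $e^{-O(q^3/\Delta)}$.

\section{A Short History of the Problem}\label{sec:history}

\subsection*{Restricted arrivals}
Edges arriving in random order were studied in \cite{AMSZ03,BMM12,BGW21,KLSST22,DGS25}, and $(1+o(1))\Delta$ colors suffice there for $\Delta=\omega(\log n)$ \cite{BGW21}. Cohen, Peng, and Wajc \cite{CPW19} obtained the same guarantee for one-sided vertex arrivals in bipartite graphs. Saberi and Wajc \cite{SW21} beat greedy under general vertex arrivals.

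\subsection*{Adversarial edge arrivals}
The works closest to ours are \cite{KLSST22,BSVW24,BSVW25}. From \cite{KLSST22} we take the aim of reducing to the tree case, and the use of random sparsification. The weight martingale is from \cite{BSVW24}. Treating bad vertices separately, and showing that no vertex has many bad neighbors, is an idea of \cite{BSVW25}. That paper also gives a deterministic algorithm with $\Delta+O(\Delta^{15/16}\log^{1/16}n)$ colors.

\subsection*{Other ingredients}
Our one-dimensional problem is a relative of Alaei's magician's problem \cite{Ala14}. Stationary distributions were used to design online contention resolution schemes by Aminian, Niazadeh, and Nuti \cite{ANN26}. Random reserves of colors appear in the work of Molloy and Reed \cite{MR00} on list edge coloring. Our $(\Delta\log n)^{1/3}$ lower bound refines the star construction of \cite{BMN92}.

\section{Reduction to Matching on Bipartite Graphs}\label{sec:reduction}

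In this section we derive both upper bounds from the following theorem, which is proved in Section~\ref{sec:algorithm}.

\begin{theorem}[Matchings on bipartite graphs]\label{thm:bip}
Let $D$ be a sufficiently large integer and let $C=D+\lceil30\sqrt{D\log D}\rceil$. There is an online matching algorithm with the following properties on every bipartite graph of maximum degree at most $D$.
\begin{enumerate}
\item[(a)] Each edge is matched with probability at least $1/C$.
\item[(b)] If $0<\eps\le1$ and two distinct vertices have degree at least $(1-\eps)C$, then the probability that both remain unmatched is at most $100\eps^{1.1}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:matching}]
Put each vertex on one of two sides, independently and uniformly. Let $D=\lceil\Delta/2+\sqrt{\Delta\log\Delta}\rceil$. Keep an edge if it crosses between the sides and is among the first $D$ crossing edges at both of its endpoints. By Hoeffding's inequality, each edge is kept with probability at least $(1-2\Delta^{-2})/2$. Run Theorem~\ref{thm:bip} on the kept edges. Each edge is then matched with probability at least $(1-2\Delta^{-2})/(2C)=1/(\Delta+O(\sqrt{\Delta\log\Delta}))$.
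\end{proof}

For coloring we need to control many vertices at once. We use a standard consequence of negative association \cite{JP83,DR98}.
\begin{quote}
(NA) Suppose that objects $z$ receive independent random labels, and consider the indicators $\one[z\text{ has label }\lambda]$. Let $f_1,\dots,f_m$ be nonnegative functions of disjoint sets of these indicators, either all nondecreasing or all nonincreasing. Then $\E\prod_gf_g\le\prod_g\E f_g$.
\end{quote}
For the rest of this section, let $K=10^6$ and $c_1=1/(2540K)$, and let $\eta_0>0$ be a sufficiently small absolute constant. We write $\ell=\log(1/\eta)$.

\begin{lemma}[Many vertices at once]\label{lem:groups}
Suppose $0<\eta\le\eta_0$ and $\eta^2D\ge K\ell$. There is an online matching algorithm for graphs of maximum degree at most $D$ with the following property. If $T$ is a set of at most $c_1\eta^2D$ vertices, each of degree at least $(1-\eta)D$, then the number $U$ of unmatched vertices in $T$ satisfies $\E\,2^U\le\exp(6c_1\eta^3D)$.
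\end{lemma}

\begin{proof}
Let $k=c_1\eta^2D$, $m=\lfloor\eta^2D/(K\ell)\rfloor$ and $\mu=D/(2m)$. Then
\begin{equation}\label{eq:groupparams}
\frac{K\ell}{2\eta^2}\le\mu\le\frac{K\ell}{\eta^2},\qquad\frac{m\ell}{2540}\le k\le\frac{m\ell}{1270}.
\end{equation}
Give each vertex an independent uniform label in $[m]\times\{0,1\}$, consisting of a group and a side. An edge is \emph{eligible} if its endpoints have the same group and different sides. Keep it if it is among the first $D'=\lceil(1+\eta)\mu\rceil$ eligible edges at both endpoints. Run Theorem~\ref{thm:bip} independently in each group, on the kept edges and with degree bound $D'$. Since $\log D'\le3\ell\le6\eta^2\mu/K$, the parameter $C'$ of that theorem is at most $(1+2\eta)\mu$.

Let $T_g$ be the part of $T$ in group $g$, let $n_g=|T_g|$, and let $U_g$ count the unmatched vertices of $T_g$. We define two indicators of irregularity.
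\begin{itemize}
\item $I_g=1$ if some vertex of $T_g$ has fewer than $(1-3\eta)\mu$ eligible edges.
\item $I'_g=1$ if some vertex in $T_g$, or joined to $T_g$ by an eligible edge, has more than $D'$ eligible edges.
\end{itemize}

First condition on all the labels. If $I_g=I'_g=0$, then each vertex of $T_g$ has at least $(1-3\eta)\mu\ge(1-5\eta)C'$ kept edges. By Theorem~\ref{thm:bip}, each such vertex is unmatched with probability at most $5\eta$, and each pair with probability at most $600\eta^{1.1}$. As $2^{U_g}\le1+U_g+2^{n_g}\one[U_g\ge2]$, in this case
\[
\E\,2^{U_g}\le f(n_g),\qquad\text{where } f(t):=1+5\eta t+600\eta^{1.1}4^t.
\]
The groups run independently, so for any labels
\begin{equation}\label{eq:alllabels}
\E[2^U\mid\text{labels}]\le\prod_gf(n_g)(1+2^{n_g}I_g)(1+2^{n_g}I'_g).
\end{equation}

Next condition only on the labels of $T$. We claim that $I_g$ and $I'_g$ each equal $1$ with probability at most $\eta^28^{n_g}$. This is trivial if $n_g>\ell$, so suppose $n_g\le\ell$; in particular $n_g\le\eta\mu/2$. Each vertex of $T_g$ has at least $(1-2\eta)D$ neighbors outside $T$, so a Chernoff bound gives $\Prob[I_g=1]\le n_ge^{-\eta^2\mu/2}$. Given its label, a vertex in group $g$ has at most $n_g$ eligible edges to $T$, and a binomial number with mean at most $\mu$ to other vertices. The expected number of vertices in $T_g$ or joined to it by an eligible edge is at most $n_g(1+\mu)$. Hence $\Prob[I'_g=1]\le n_g(1+\mu)e^{-\eta^2\mu/12}$. By \eqref{eq:groupparams}, both bounds are at most $\eta^2$, which proves the claim.

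Both $I_g$ and $I'_g$ are functions of the indicators of the two labels of group $g$ on vertices outside $T$. The first is nonincreasing and the second is nondecreasing. Apply Cauchy--Schwarz to separate the $I_g$ from the $I'_g$ in \eqref{eq:alllabels}, and then apply (NA) to each product. Since $(1+2^tI)^2\le1+3\cdot4^tI$ for $I\in\{0,1\}$, we get
\[
\E[2^U\mid\text{labels of }T]\le\prod_gf(n_g)\big(1+3\eta^232^{n_g}\big)\le\prod_g\big(1+5\eta n_g+2500\eta^{1.1}128^{n_g}\big).
\]
Finally, $\E n_g\le k/m$ and $\E\,128^{n_g}\le e^{127k/m}\le\eta^{-0.1}$ by \eqref{eq:groupparams}. One more application of (NA) gives
\[
\E\,2^U\le(1+5\eta k/m+2500\eta)^m\le e^{6\eta k},
\]
because $k\ge2500m$ when $\eta_0$ is small.
\end{proof}

The next lemma lowers the maximum degree by a constant factor, using nearly one color per unit of degree.

\begin{lemma}[One phase]\label{lem:phase}
Suppose $0<\eta\le\eta_0$ and $\eta^2D\ge2K\ell$, and let $P=\lfloor D/100\rfloor$. There is an online algorithm that, given an $n$-vertex graph $G$ of maximum degree at most $D$, properly colors some of its edges with colors from $[P]$. With probability at least $1-2n\exp(-c_2\eta^3D^2)$, the uncolored edges have maximum degree at most $D-P+2\eta D$. Here $c_2>0$ is an absolute constant.
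\end{lemma}

\begin{proof}
Set
\[
s=\lfloor\eta D/2\rfloor,\qquad b=\lceil\eta D\rceil,\qquad k=\lfloor c_1\eta^2D/2\rfloor,\qquad D_i=D-(i-1)+s\quad(1\le i\le P+1).
\]
Note that $0.99D\le D_i\le1.01D$ and $k\ge c_1\eta^2D/3$.

\smallskip\noindent\emph{The algorithm.}
Each vertex $u$ puts each color of $[P]$ in its \emph{reserve} $R_u$ independently with probability $\eta$. Let $H_1=G$. Round $i\in[P]$ receives the edges of a graph $H_i$ in their order of arrival. Let $H'_i$ consist of those edges that are among the first $D_i$ edges of $H_i$ at both endpoints. The round runs Lemma~\ref{lem:groups} on $H'_i$, with parameters $D_i$ and $\eta$ and with fresh randomness. From the output it deletes every edge with an endpoint that reserves $i$. Call the resulting matching $M_i$, and let $H_{i+1}=H_i\setminus M_i$. This process is online, since an arriving edge can be passed through all the rounds at once.

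A vertex becomes \emph{bad}, and stays bad, as soon as its current degree in some $H_i$ with $i\le P+1$ exceeds $D_i$. After an edge has passed through the rounds, it is colored as follows. These decisions do not affect the rounds.
\begin{itemize}
\item If neither endpoint is bad and the edge lies in $M_i$, it gets color $i$.
\item If one endpoint $v$ is bad and the other endpoint $u$ is not, it gets any color of $R_u$ that is unused at both $u$ and $v$, if there is one.
\item In all other cases it stays uncolored.
\end{itemize}
The second rule never creates a conflict. Neither does the first. Indeed, at a vertex $u$ that is not yet bad, the second rule has used only colors of $R_u$, while the first uses distinct colors outside $R_u$.

\smallskip\noindent\emph{Two good events.}
Let $\mathcal E_1$ be the event that every vertex has fewer than $k$ neighbors that ever become bad. Let $\mathcal E_2$ be the event that, for every vertex $v$ and every set $S$ of $b$ colors, fewer than $b$ neighbors $u$ of $v$ have $|R_u\cap S|<k$. We show that together they imply the degree bound.

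Fix a vertex $v$. If fewer than $b$ colors are unused at $v$ at the end, then at most $D-P+b$ of its edges are uncolored. Otherwise, let $S$ be a set of $b$ colors never used at $v$. Fewer than $k$ edges join $v$ to vertices that ever become bad. Consider any other uncolored edge $(v,u)$. If $v$ was not bad when this edge was handled, the edge lies in $H_{P+1}$, and there are at most $D_{P+1}$ such edges. If $v$ was bad, then all of $R_u\cap S$ had been used at $u$. Colors of $R_u$ are used at $u$ only on edges to bad neighbors, so $|R_u\cap S|<k$, and there are fewer than $b$ such edges. In all cases, $v$ has at most $D-P+s+k+b\le D-P+2\eta D$ uncolored edges.

\smallskip\noindent\emph{The event $\mathcal E_2$.}
For fixed $S$, the variables $|R_u\cap S|$ are independent binomials with mean $\eta b\ge\eta^2D\ge2k$. Each is below $k$ with probability at most $e^{-\eta^2D/8}$. Since $\binom Db\le(e/\eta)^b\le e^{2\ell b}$, the event $\mathcal E_2$ fails with probability at most
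\[
n\binom Pb\binom Db e^{-b\eta^2D/8}\le n\,e^{4\ell b-b\eta^2D/8}\le n\,e^{-\eta^3D^2/16}.
\]

\smallskip\noindent\emph{The event $\mathcal E_1$.}
We now expose the rounds one after another, each on its entire input, and we expose the reservations of color $i$ with round $i$. Degrees refer to the final graphs. Let $B_i$ be the set of vertices with degree greater than $D_j$ in $H_j$ for some $j\le i$. Then $B_i$ is determined before round $i$, and $B_{P+1}$ is the set of vertices that ever become bad. Call $i$ \emph{calm} if every vertex has fewer than $k$ neighbors in $B_i$.

Define the \emph{lag} of $v$ by $\lambda_i(v)=\deg_{H_i}(v)-(D-i+1)$. Then $\lambda_1(v)\le0$, and $\lambda_{i+1}(v)-\lambda_i(v)$ is the indicator that $M_i$ misses $v$. Fix a set $T$ of $k$ vertices. Let $T_i=\{v\in T:0\le\lambda_i(v)\le s\}$ if $i$ is calm, and $T_i=\emptyset$ otherwise. Let $Z_i$ count the vertices of $T_i$ missed by $M_i$.

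A vertex $v\in T_i$ has degree at most $D_i$ in $H_i$. So each of its edges in $H_i\setminus H'_i$ leads to $B_i$, and
\[
\deg_{H'_i}(v)\ge D_i-s-k\ge(1-\eta)D_i.
\]
Thus Lemma~\ref{lem:groups} applies to $T_i$, with bound $\exp(6c_1\eta^3D_i)\le e^{19\eta k}$. At most $k$ edges of the output matching touch $T_i$. Each is deleted independently with probability at most $2\eta$, and each deletion uncovers at most two vertices. This costs a further factor of $(1+6\eta)^k$. Therefore $\E[2^{Z_i}\mid\text{earlier rounds}]\le e^{25\eta k}$, and $Z=\sum_{i\le P}Z_i$ satisfies $\E\,2^Z\le e^{25\eta kP}$.

Suppose that $\mathcal E_1$ fails, and let $i^*\le P+1$ be the first index that is not calm. Some vertex has a set $T$ of $k$ neighbors in $B_{i^*}$. The lag of each $v\in T$ rises from $0$ to $s+1$ during rounds before $i^*$, all of which are calm. Hence $Z\ge(s+1)k$ for this $T$. By Markov's inequality and a union bound, $\mathcal E_1$ fails with probability at most
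\[
nD^k\,2^{-(s+1)k}e^{25\eta kP}\le n\exp\Big(-\eta Dk\big(\tfrac{\log2}2-0.25-0.01\big)\Big)\le n\,e^{-0.08\eta Dk}.
\]
Here we used $\eta D\ge\sqrt D\ge100\log D$. Since $k\ge c_1\eta^2D/3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi(D)=A\big(\sqrt{D\log D}+(D\log n)^{1/3}\big)$ for a large constant $A$. Greedy uses fewer than $2\Delta$ colors, so it suffices to achieve $\Delta+O(\phi(\Delta))$.

Put $\Delta_0=\Delta$. As long as $\phi(\Delta_j)\le\eta_0\Delta_j$, phase $j$ applies Lemma~\ref{lem:phase} to the edges left uncolored by the earlier phases. It uses $D=\Delta_j$, $\eta=\phi(\Delta_j)/\Delta_j$, and a new palette, and we set
\[
\Delta_{j+1}=\Delta_j-\lfloor\Delta_j/100\rfloor+\lfloor2\phi(\Delta_j)\rfloor\le0.995\Delta_j.
\]
The lemma applies because $\eta^2D\ge A^2\log D\ge2K\ell$, and because the input of a phase is independent of its own randomness. As $\eta^3D^2\ge A^3\log n$, each phase fails with probability at most $n^{-2}$. There are fewer than $n$ phases.

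Let $J$ be the first index with $\phi(\Delta_J)>\eta_0\Delta_J$. The remaining edges are colored greedily with new colors, as is any edge that would violate the degree bound of a phase. If no phase fails, the number of colors is at most
\[
\sum_{j<J}\lfloor\Delta_j/100\rfloor+2\Delta_J\le\Delta+2\sum_{j<J}\phi(\Delta_j)+2\phi(\Delta_J)/\eta_0.
\]
This is $\Delta+O(\phi(\Delta))$, since $\phi(\Delta_j)\le0.995^{j/3}\phi(\Delta)$.
\end{proof}

\section{Algorithmic Description and Independent Signals}\label{sec:algorithm}

We now prove Theorem~\ref{thm:bip}, starting with the problem faced by a single vertex.

\subsection{Online budgeting}
In the next lemma, request $t$ has size $j_t$ and is present with probability $h_t$. If it is present, we accept a fraction $\alpha_t$ of it.

\begin{lemma}[Online budgeting]\label{lem:queue}
Fix $\sigma>0$ and a sequence of triples $(h_t,j_t,r_t)$ with $0<h_t<1$ and $0<j_t/\sigma\le r_t<1$. Let $\xi_t\sim\mathrm{Ber}(h_t)$ be independent. There are functions $\alpha_t:\{0,1\}^{t-1}\to[0,1]$, with $\alpha_t$ determined by $\sigma$ and the first $t$ triples, such that the following holds. Write $\alpha_t=\alpha_t(\xi_1,\dots,\xi_{t-1})$ and
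\[
X_t=\sum_{i\le t}j_i\big(\xi_i\alpha_i-h_i(1-r_i)\big).
\]
\begin{enumerate}
\item[(a)] $\E\alpha_t=1-r_t$ and $\E(1-\alpha_t)^2\le9r_t^2$.
\item[(b)] $X_t\le3\sigma$ for every value of $(\xi_1,\dots,\xi_t)$, and $\E X_t^2\le3\sigma^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi(y)=y^2e^{-y/\sigma}/(2\sigma^3)$ for $y>0$, and $\pi(y)=0$ otherwise. A variable $Q$ with this density has mean $3\sigma$, variance $3\sigma^2$, and $\E Q^{-2}=1/(2\sigma^2)$. We define an auxiliary queue, starting from $Q_0\sim\pi$ independent of $\xi$.

In step $t$, write $h,j,r$ for $h_t,j_t,r_t$, and put $\lambda=h(1-r)$. For $y>0$ define
\[
\pi'(y)=(1-\lambda)\pi(y)+\lambda\pi(y-j),\qquad A(y)=\frac{(1-r)\pi(y-j)}{\pi'(y)}.
\]
We have $\pi(y)\ge e^{-j/\sigma}\pi(y-j)\ge(1-r)\pi(y-j)$, so $0\le A(y)\le1$. Using fresh randomness, sample $\zeta_t\sim\mathrm{Ber}(\lambda)$ and let $Q'_t=Q_{t-1}+j\zeta_t$. Then sample $\chi_t\sim\mathrm{Ber}(A(Q'_t))$ and let
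\[
Q_t=Q'_t-j\xi_t\chi_t.
\]
Since $A(y)=0$ for $y\le j$, the queue stays positive.

We claim that every $Q_t$ has density $\pi$. If $Q_{t-1}$ does, then $Q'_t$ has density $\pi'$. The variable $\xi_t$ is independent of $(Q'_t,\chi_t)$. So the part of the law of $Q'_t$ on which $\xi_t\chi_t=1$ has density $hA(y)\pi'(y)=\lambda\pi(y-j)$. Shifting this part down by $j$ gives total density $(1-\lambda)\pi+\lambda\pi=\pi$, as claimed.

Now define $\alpha_t=\E[\chi_t\mid\xi_1,\dots,\xi_{t-1}]$. Then $\E\alpha_t=\int A\pi'=1-r$. For $y>j$ we have $\pi(y-j)/\pi(y)\ge(1-j/y)^2$, and hence $A(y)\ge(1-r)(1-j/y)^2$. So $1-A(y)\le r+2j/y$ for all $y>0$. As $Q'_t\ge Q_{t-1}$, Jensen's inequality gives
\[
\|1-\alpha_t\|_2\le\|r+2j/Q_{t-1}\|_2\le r+\sqrt2\,j/\sigma\le3r.
\]
This proves (a).

For (b), write $Q_t=Q_0+\sum_{i\le t}j_i(\zeta_i-\xi_i\chi_i)$. The variables $Q_0$ and $\zeta_i$ are independent of $\xi$, and $(\chi_i,\xi_1,\dots,\xi_{i-1})$ is independent of $(\xi_i,\xi_{i+1},\dots)$. Therefore
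\[
\E[Q_t\mid\xi_1,\dots,\xi_t]=3\sigma-X_t.
\]
The left side is nonnegative, and every value of $(\xi_1,\dots,\xi_t)$ has positive probability. Hence $X_t\le3\sigma$ always. By Jensen's inequality, $\E X_t^2\le\operatorname{Var}Q_t=3\sigma^2$.
\end{proof}

\subsection{The algorithm}
Set
\[
q=\lceil30\sqrt{D\log D}\rceil,\qquad C=D+q,\qquad\sigma=\frac q{12C},\qquad\beta=\frac4\sigma.
\]
For large $D$ we have $C\le2D$, $q^2\ge450\,C\log(C/q)$ and $q^2\ge192\,C$. In Algorithm~\ref{alg:match}, each vertex maintains its own list of triples and its own copy of Lemma~\ref{lem:queue}. It continues to do so after it is matched.

\begin{algorithm}[ht]
\caption{Computes a matching online in a bipartite graph of maximum degree at most $D$.}\label{alg:match}
$F_v\gets1$ and $a_v\gets C$ for every vertex $v$\;
\For{each arriving edge $e=(u,v)$}{
$h_u\gets a_u/(2C)$,\quad $h_v\gets a_v/(2C)$,\quad $r_u\gets\beta/a_v$,\quad $r_v\gets\beta/a_u$\;
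$p\gets1/\big(C(1-r_u-r_v)\big)$,\quad $\gamma\gets p/(h_uh_v)$,\quad $j_u\gets\gamma h_u$,\quad $j_v\gets\gamma h_v$\;
Append $(h_u,j_v,r_v)$ to the list of $v$, and $(h_v,j_u,r_u)$ to the list of $u$\;
For $z\in\{u,v\}$, let $\alpha_z$ be the newest function that Lemma~\ref{lem:queue} gives for the list of $z$, evaluated at the signals $z$ has received so far\;
$\alpha\gets\min(\alpha_u,\alpha_v)$\;
Independently for $z\in\{u,v\}$, send the other endpoint a \emph{signal} $s_z$, where $s_z\sim\mathrm{Ber}(h_z/F_z)$ if $z$ is unmatched and $s_z=0$ otherwise\;
\lIf{$s_u=s_v=1$}{match $e$ with probability $\gamma\alpha$}
$F_v\gets F_v-j_vs_u\alpha$,\quad $F_u\gets F_u-j_us_v\alpha$,\quad $a_u\gets a_u-1$,\quad $a_v\gets a_v-1$\;
}
\end{algorithm}

The quantities $h,r,p,\gamma,j$ depend only on the input, so they are not random. When an edge arrives we have $a_u,a_v>q$, and consequently
\begin{equation}\label{eq:params}
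r_v\le\frac{48C}{q^2}\le\frac14,\qquad p\le\frac2C,\qquad\gamma\le\frac{8C}{q^2}\le\frac14,\qquad j_v=\frac p{h_u}\le\frac4{a_u}=\sigma r_v.
\end{equation}
The same bounds hold for $u$. In particular, the triples satisfy the hypotheses of Lemma~\ref{lem:queue}.

We use the following notation for a fixed vertex $v$ whose neighbors, in order of arrival, are $u_1,\dots,u_d$. On the edge $(v,u_t)$, let $(h_t,j_t,r_t)$ be the triple appended by $v$, and let $s_t$ be the signal received by $v$. Let $p_t=j_th_t$ be the value of $p$. Write $\alpha_t$ and $\alpha'_t$ for the values of $\alpha_v$ and $\alpha_{u_t}$, and write $\rho_t=\beta/(C-t+1)$ for the value of $r_{u_t}$. Then
\begin{equation}\label{eq:rho}
p_t(1-r_t)=\frac1C+p_t\rho_t,\qquad\sum_{t\le d}p_t\rho_t\le\frac{2\beta}C\log\frac Cq\le\frac q{4C}.
\end{equation}
Let $X_t$ be the quantity of Lemma~\ref{lem:queue}, evaluated at $s_1,\dots,s_t$. After $t$ edges of $v$ have arrived,
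\begin{equation}\label{eq:F}
F_v=1-\sum_{i\le t}j_is_i\min(\alpha_i,\alpha'_i)=\frac{C-t}C-\sum_{i\le t}p_i\rho_i-X_t+\sum_{i\le t}j_is_i(\alpha_i-\alpha'_i)_+.
\end{equation}

\begin{lemma}[The algorithm is well defined]\label{lem:defined}
In every execution, $F_v\ge a_v/(2C)>0$ at all times.
\end{lemma}

\begin{proof}
The bound $X_t\le3\sigma=q/(4C)$ holds for every sequence of signals. By \eqref{eq:rho} and \eqref{eq:F}, $F_v\ge(C-t)/C-q/(2C)$. Finally, $a_v=C-t\ge q$.
\end{proof}

\subsection{Independence of the signals}
Define the weight $w_v=\one[v\text{ is unmatched}]/F_v$. Condition on the execution before an edge $(u,v)$ arrives, and let $w_v^+$ be the weight of $v$ afterwards. Then
\begin{equation}\label{eq:step}
\E s_u=h_uw_u,\qquad\E[w_v^+\mid s_u]=w_v.
\end{equation}
The second identity is trivial if $v$ is already matched. Otherwise, given $s_u$, the vertex $v$ becomes matched with probability $\theta=s_u\gamma\alpha h_v/F_v$, and $F_v$ is multiplied by exactly $1-\theta$. In particular, every weight is a martingale.

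\begin{lemma}[Independent signals]\label{lem:indep}
Fix $v$, and let $\xi_t\sim\mathrm{Ber}(h_t)$ be independent. For every real function $f$ of the indicated arguments, the following identities hold.
\begin{enumerate}
\item[(a)] $\E[w_vw_{u_t}f(s_1,\dots,s_{t-1})]=\E f(\xi_1,\dots,\xi_{t-1})$, where the weights are taken just before $(v,u_t)$ arrives.
\item[(b)] $\E[w_vf(s_1,\dots,s_d)]=\E f(\xi_1,\dots,\xi_d)$, where $w_v$ is the final weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y_i$ be the process that equals $w_{u_i}$ until $(v,u_i)$ arrives, and equals $s_i/h_i$ afterwards. We claim that $w_v\prod_{i\in J}Y_i$ is a martingale for every $J\subseteq[d]$.

An edge that does not contain $v$ contains at most one $u_i$, because the graph is bipartite. It therefore changes at most one factor, and that factor is a martingale. An edge $(v,u_i)$ with $i\notin J$ changes only $w_v$. An edge $(v,u_i)$ with $i\in J$ changes $w_v$ and $Y_i$, and \eqref{eq:step} gives $\E[w_v^+s_i/h_i]=w_vw_{u_i}$. This proves the claim.

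The martingale starts at $1$. Evaluating it at the end proves (b) when $f$ is a monomial. Taking $J=J'\cup\{t\}$ with $J'\subseteq[t-1]$, and stopping just before $(v,u_t)$, proves (a) when $f$ is a monomial. Monomials span all functions on the Boolean cube.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
For (a), consider an edge $(u,v)$. Given the past, it is matched with probability
\[
h_uw_u\cdot h_vw_v\cdot\gamma\alpha\ge p\,w_uw_v(\alpha_u+\alpha_v-1).
\]
Apply Lemma~\ref{lem:indep}(a) at each endpoint, together with Lemma~\ref{lem:queue}(a). This gives $\E[w_uw_v]=1$, $\E[w_uw_v\alpha_v]=1-r_v$ and $\E[w_uw_v\alpha_u]=1-r_u$. Hence the edge is matched with probability at least $p(1-r_u-r_v)=1/C$.

For (b), let $v$ have degree $d\ge(1-\eps)C$. Since $d\le D$, we have $\eps\ge q/C$. From now on $F_v$ and $w_v$ denote final values. Let $\widetilde\E Z=\E[w_vZ]$, which is expectation under a probability measure. Put $x=\eps^{-0.1}$ and $y=\eps^{0.6}$. By \eqref{eq:F}, $F_v\le V_1+V_2$, where
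\[
V_1=\eps+|X_d|+x\sum_tj_t\rho_ts_t,\qquad V_2=\sum_tj_ts_t(1-\alpha'_t)\one[1-\alpha'_t>x\rho_t].
\]

By Lemma~\ref{lem:indep}(b), the $s_t$ are independent Bernoulli variables under $\widetilde\E$. Thus $\widetilde\E X_d^2\le3\sigma^2\le\eps^2$. By \eqref{eq:rho}, the sum $\sum_tj_t\rho_ts_t$ has mean at most $\eps/4$. Its variance is at most $\eps^2/4$, because $j_t\rho_t\le1/q\le\eps$ by \eqref{eq:params}. It follows that
\[
\widetilde\E V_1^2\le9x^2\eps^2.
\]

To bound $V_2$, note that $\alpha'_t$ is determined before $(v,u_t)$ arrives. By the martingale property and \eqref{eq:step},
\[
\widetilde\E\big[s_t(1-\alpha'_t)^2\big]=h_t\,\E\big[w_vw_{u_t}(1-\alpha'_t)^2\big],
\]
where on the right the weights are taken just before that edge. Lemma~\ref{lem:indep}(a) at the vertex $u_t$, together with Lemma~\ref{lem:queue}(a), bounds this by $9h_t\rho_t^2$. Hence
\[
\widetilde\E V_2\le\sum_t\frac{j_t\cdot9h_t\rho_t^2}{x\rho_t}=\frac9x\sum_tp_t\rho_t\le\frac{3\eps}x.
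\]

Considering which of $V_1,V_2$ is larger shows that $F_v\one[F_v>y]\le4V_1^2/y+2V_2$. Since $w_vF_v$ is the indicator that $v$ is unmatched,
\begin{equation}\label{eq:tail}
\Prob[v\text{ is unmatched and }F_v>y]=\widetilde\E\big[F_v\one[F_v>y]\big]\le\frac{36x^2\eps^2}y+\frac{6\eps}x\le42\eps^{1.1}.
\end{equation}

Now let $v'$ be the second vertex, which also satisfies \eqref{eq:tail}. The product $w_vw_{v'}$ is a martingale at every step except the edge $(v,v')$, if that edge exists. At that step, Lemma~\ref{lem:defined} shows that each weight grows by a factor of at most $1/(1-\gamma)\le4/3$. So $\E[w_vw_{v'}]\le2$. The probability that both vertices are unmatched and $F_v,F_{v'}\le y$ is therefore at most $2y^2=2\eps^{1.2}$. Adding \eqref{eq:tail} for $v$ and for $v'$ gives at most $86\eps^{1.1}$.
\end{proof}

\section{Tightness of the Bounds}\label{sec:tight}

Throughout this section $\Delta$ is sufficiently large and $C=\Delta+q$. To \emph{join} two sets of vertices means to add all edges between them.

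\subsection{The lower bound for matching}
Consider an algorithm as in the second part of Theorem~\ref{thm:matching}. Increasing $q$ only weakens the hypothesis, so it suffices to prove the bound when $\sqrt\Delta\le q\le\sqrt{\Delta\log\Delta}$. The probability of matching an edge is determined by the input up to that edge. By discarding matched edges at random, we may therefore assume that each edge is matched with probability \emph{exactly} $1/C$.

For a vertex set $W$, let $x(W)$ be the fraction of $W$ that is currently unmatched. We use two observations. First, if every vertex of $W$ has degree $\Delta-r$, then $\E x(W)=(r+q)/C$. Second, suppose that the input may be continued by $m$ edges between disjoint sets $W$ and $W'$. Counting the matched ones gives
\begin{equation}\label{eq:continue}
\E\min\big(|W|\,x(W),\ |W'|\,x(W')\big)\ge m/C.
\end{equation}

We first show that the algorithm cannot match the vertices of a set in an all-or-nothing fashion.

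\begin{lemma}[Unmatched vertices are spread out]\label{lem:spread}
Fix a bipartite input of maximum degree at most $\Delta$ that touches at most $4\Delta$ vertices. Let $W$ be a set of $N$ vertices on one side, all of degree $\Delta-r$, where $\Delta^{2/3}\le r\le N\le\Delta^{5/6}$. Then $r/(2\Delta)\le x(W)\le1/2$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Take a set $W^*$ of $\Delta$ new vertices and join it to $\Delta-r$ further new vertices. This does not change $x(W)$. Write $x^*=x(W^*)$, so that $\E x^*=(r+q)/C\le2r/C$.

One possible continuation joins $W^*$ to $r$ new vertices. By \eqref{eq:continue}, $\E\min(x^*,r/\Delta)\ge r/C$. Hence $\E(x^*-r/\Delta)_+\le q/C$.

Another continuation adds an $r$-regular bipartite graph between $W$ and a uniformly random $N$-subset $W'$ of $W^*$. By \eqref{eq:continue}, $\E\min(x(W),x(W'))\ge r/C$. Given $x^*$, the variable $x(W')$ has mean $x^*$ and variance at most $x^*/N$. So $\E|x(W')-x^*|\le\sqrt{2/C}$. Now
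\[
\min(x(W),x(W'))\le\min(x(W),r/\Delta)+(x^*-r/\Delta)_++|x(W')-x^*|.
\]
Taking expectations and rearranging,
\[
\E\big(r/\Delta-x(W)\big)_+\le\frac r\Delta-\frac rC+\frac qC+\sqrt{\frac2C}\le\frac{2q}C+\sqrt{\frac2C}=o(r/\Delta).
\]
By Markov's inequality, $\Prob[x(W)<r/(2\Delta)]=o(1)$. Also $\Prob[x(W)>1/2]\le2(r+q)/C=o(1)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:matching}]
Let $N_0>N_1>\dots>N_J$ be the powers of $4$ in $[2\Delta^{2/3},\Delta^{5/6}]$, so that $J=\Omega(\log\Delta)$. Put $r_J=N_J$ and $r_k=r_{k+1}+N_k/2$. Then $N_k/2\le r_k\le N_k$.

We build a random input, independently of the algorithm. At stage $k$ there are sets $L_k$ and $R_k$ of size $N_k$, on opposite sides and with no edges between them, and all their vertices have degree $\Delta-r_k$. To start, join each of $L_0$ and $R_0$ to its own set of $\Delta-r_0$ new vertices. Stage $k<J$ proceeds as follows.
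\begin{enumerate}
\item Split $L_k$ into halves $L^1,L^2$ and $R_k$ into halves $R^1,R^2$. Join $L^1$ to $R^2$, and join $L^2$ to $R^1$.
\item Choose $i\in\{1,2\}$ uniformly, and let $R_{k+1}$ be a uniformly random half of $R^i$.
\item Let $L_{k+1}$ be a uniformly random half of $L^i$.
\end{enumerate}
Let $Z_k=x(L_k)-x(R_k)$ at the start of stage $k$, and let $Z'_k=x(L^i)-x(R_{k+1})$ after step (2). Step (1) does not change $x(L_k)-x(R_k)$, whatever the algorithm does. Steps (2) and (3) preserve the difference in expectation. Hence $Z_0,Z'_0,Z_1,Z'_1,\dots,Z_J$ is a martingale.

At the end we may join $L_J$ to $R_J$, so \eqref{eq:continue} gives $\E\min(x(L_J),x(R_J))\ge r_J/C$. Both fractions have mean $(r_J+q)/C$. It follows that
\begin{equation}\label{eq:Zsmall}
\E|Z'_k|\le\E|Z_J|\le2q/C\qquad\text{for all }k<J.
\end{equation}

Let $\theta=20q/C\ge10/\sqrt\Delta$. Fix $k<J$, and write $N=N_{k+1}$ and $x=x(L^i)$ after step (2). By Lemma~\ref{lem:spread} and \eqref{eq:Zsmall}, with probability at least $0.8$ we have
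\begin{equation}\label{eq:goodstage}
\frac N{4\Delta}\le x\le\frac12\qquad\text{and}\qquad|Z'_k|\le\theta.
\end{equation}
Condition on a history up to step (2) for which \eqref{eq:goodstage} holds. The number $S$ of unmatched vertices in $L_{k+1}$ is hypergeometric, with mean $Nx\ge1$ and variance $Nx(1-x)\frac N{2N-1}\ge Nx/4$. Expectations of continuous convex functions of a sample sum are no larger without replacement than with replacement \cite[Theorem 4]{Hoe63}. So
\[
\E(S-Nx)^4\le Nx+3(Nx)^2\le4(Nx)^2.
\]
By the Paley--Zygmund inequality, $(S-Nx)^2\ge Nx/8$ with probability at least $1/256$. In that event,
\[
(Z_{k+1}-Z'_k)^2=\frac{(S-Nx)^2}{N^2}\ge\frac x{8N}\ge\frac1{32\Delta}.
\]

Let $\psi(z)=z^2$ for $|z|\le2\theta$, and $\psi(z)=4\theta|z|-4\theta^2$ otherwise. This function is convex, and $0\le\psi(z)\le4\theta|z|$. For $|z|\le\theta$ and any $y$, it satisfies
\[
\psi(z+y)-\psi(z)-\psi'(z)y\ge\min(y^2,\theta^2).
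\]
We use this when \eqref{eq:goodstage} holds, and convexity otherwise, to obtain
\[
\E\psi(Z_{k+1})\ge\E\psi(Z'_k)+\frac{0.8}{256\cdot32\Delta}\ge\E\psi(Z_k)+\Omega(1/\Delta).
\]
Summing over $k$ and applying \eqref{eq:Zsmall} gives
\[
\Omega(J/\Delta)\le\E\psi(Z_J)\le4\theta\cdot\frac{2q}C\le\frac{160q^2}{\Delta^2}.
\]
Hence $q^2=\Omega(\Delta\log\Delta)$.
\end{proof}

\subsection{The lower bound for coloring}
Now let $q$ be an integer. An algorithm \emph{fails} if it uses more than $C$ colors. We number its colors in order of first use, so it fails exactly when it uses a color outside $[C]$. All inputs below are bipartite and have maximum degree at most $\Delta$.

\begin{lemma}[Amplification]\label{lem:amplify}
Suppose that every online algorithm fails with probability at least $\delta$ on some input with $n_0$ vertices. If $n\ge n_0\lceil1/\delta\rceil$, then every online algorithm fails with probability at least $1/2$ on some input with $n$ vertices.
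\end{lemma}

\begin{proof}
We choose inputs on $\lceil1/\delta\rceil$ disjoint blocks of $n_0$ vertices, one block after another. Conditioned on not having failed on the earlier blocks, the algorithm acts as an online algorithm on the next block. Choose an input on which this conditioned algorithm fails with probability at least $\delta$. The choice does not depend on the actual execution, so the adversary is oblivious. The algorithm survives all the blocks with probability at most $(1-\delta)^{1/\delta}\le1/e$.
\end{proof}

\begin{lemma}[Stars]\label{lem:stars}
There is an absolute constant $A'$ such that the following holds. If $\sqrt{\Delta\log\Delta}\le q\le\Delta/80$ and $n\ge\exp(A'q^3/\Delta)$, then every online algorithm fails with probability at least $1/2$ on some input with $n$ vertices.
\end{lemma}

\begin{proof}
Let $r=5q$, $m=80q^2/\Delta\le q$ and $N=\Delta\lceil3^m\rceil$. The input begins with $N$ disjoint stars, each with $\Delta-r$ edges. It continues in one of two ways, each with probability $1/2$.
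\begin{enumerate}
\item[(I)] Partition the centers into fixed blocks of size $\Delta$, and join each block to its own set of $r$ new vertices.
\item[(II)] Choose a uniformly random center, and join it to a uniformly random set of $r$ other centers.
\end{enumerate}
Condition on any coloring of the stars from $[C]$. We show that at least one continuation cannot be colored from $[C]$. Each center $u$ has a set $A_u$ of $r+q=6q$ unused colors. Let $p_c$ be the fraction of centers with $c\in A_u$, so that $\sum_cp_c=r+q$.

Suppose that (I) can be colored. It has $Nr$ edges, and color $c$ appears on at most $\min(p_cN,rN/\Delta)$ of them. Hence $\sum_c\min(p_c,r/\Delta)\ge r$, or equivalently $\sum_c(p_c-r/\Delta)_+\le q$. Call $c$ \emph{popular} if $p_c>2r/\Delta$. The sum of $p_c$ over popular colors is then at most $2q$. So some center $v$ has at most $2q$ popular colors in $A_v$, and there is a set $S\subseteq A_v$ of $4q$ colors that are not popular.

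The average of $|A_u\cap S|$ over all centers is at most $4q\cdot2r/\Delta=m/2$. Thus at least half of the centers have $|A_u\cap S|\le m$. For each of these, a uniformly random $2q$-subset $S'$ of $S$ avoids $A_u$ with probability
\[
\prod_{0\le i<|A_u\cap S|}\frac{2q-i}{4q-i}\ge3^{-m}.
\]
Some choice of $S'$ therefore avoids $A_u$ for at least $3^{-m}N/2\ge\Delta/2\ge r$ centers $u$, none of which is $v$. If $v$ is joined to $r$ of them, the $5q$ new edges need distinct colors from $A_v\setminus S'$. This set has only $4q$ elements.

So the algorithm fails on the random input, and hence on some fixed input, with probability at least $\delta=N^{-(r+1)}/2$. The input has at most $n_0=2N\Delta$ vertices. Since $q^2/\Delta\ge\log\Delta$, we have $\log N=O(q^2/\Delta)$, and so $\log(n_0\lceil1/\delta\rceil)=O(q^3/\Delta)$. Lemma~\ref{lem:amplify} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
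Let $q_1=\lfloor\min\{\Delta/80,(\Delta\log n/A')^{1/3}\}\rfloor$. If $q_1\ge\sqrt{\Delta\log\Delta}$, then $q^*=O(q_1)$, and we apply Lemma~\ref{lem:stars} with $q=q_1$.

Otherwise $q^*=O(\sqrt{\Delta\log\Delta})$. Take $q=\lfloor c'\sqrt{\Delta\log\Delta}\rfloor$ for a small constant $c'>0$, and let $\delta=\Delta^{-1/2}$. Suppose that some algorithm fails with probability less than $\delta$ on every input with $6\Delta$ vertices. Choose a color of $[C]$ uniformly in advance, and output the edges that receive it. This online algorithm matches each edge with probability at least
\[
\frac{1-\delta}C\ge\frac1{\Delta+q+4\sqrt\Delta},
\]
which contradicts Theorem~\ref{thm:matching} when $c'$ is small. So Lemma~\ref{lem:amplify} applies with $n_0=6\Delta$, and $n_0\lceil1/\delta\rceil\le\Delta^2\le n$.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:conclusions}

For $n\ge\Delta^2$, we have determined the second-order term of randomized online edge coloring against an oblivious adversary. The most natural remaining question concerns deterministic algorithms, or equivalently adaptive adversaries. The best upper bound we know there is $\Delta+O(\Delta^{15/16}\log^{1/16}n)$ \cite{BSVW25}. Lemma~\ref{lem:indep} needs the neighbors of each vertex to be fixed in advance, so our proof does not extend to that setting. Can a deterministic algorithm use $\Delta+O(\sqrt{\Delta\log n})$ colors?

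It would also be interesting to know whether fewer colors suffice when $n$ is close to $\Delta$, and whether the bound of Theorem~\ref{thm:main} can be achieved in polylogarithmic time per edge.

\end{document}
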